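# Planar sets with separated distances have linear diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $n$ points in the plane have all pairwise distances at least 1, and that any two of these distances are equal or differ by at least 1. We prove that the diameter is at least $cn$ for an absolute constant $c>0$. This answers a question of Erdős and is sharp up to the value of $c$.

## 1. Introduction

Erdős posed several problems about the gaps between the distances of a planar set. Pach and Spencer [PS] solved the one concerning the sum of the squared gaps. Here we treat the one concerning the smallest nonzero gap.

Call a finite set $A\subset\mathbb R^2$ *distance-separated* if any two distinct elements of $\{|p-p'|:p,p'\in A\}$, including $0$, differ by at least 1. Erdős asked whether such a set of $n$ points must have diameter at least $cn$ (Problem 100 in [Bl]).

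Kanold proved the lower bound $cn^{3/4}$ (see [Bl]). To our knowledge, the best previous general bound is $cn/\log n$, which follows from the distinct distances theorem of Guth and Katz [GK]. Linear bounds were known for sets in a half-strip (Brass [Br]) and for sets with integer distances (Solymosi [So]). In dimensions $d\ge3$, the sharp order $n^{2/d}$ follows from the distinct distances bound in the recent preprint [O].

In the plane, counting distinct distances cannot give a linear bound. A suitably dilated $\sqrt n\times\sqrt n$ grid is distance-separated and has only $O(n/\sqrt{\log n})$ distances.

**Theorem 1.** *There is an absolute constant $c>0$ such that every distance-separated set of $n\geq2$ points in the plane has diameter at least $cn$.*

Equally spaced points on a line show that the order is sharp. Erdős's stronger conjecture, that the diameter is at least $n-1$ for large $n$, is not proved here.

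**Corollary 2.** *Every set $A$ of $n\ge6$ points in the plane determines two distinct positive distances that differ by $O(\operatorname{diam}(A)/n)$.*

*Proof.* Scale so that the least such difference is 1. If all distances are at least 1, apply Theorem 1. If $0<|p-p'|<1$, the other $n-2\geq4$ points lie on the bisector of $pp'$. No two of them are at distance less than 1, since the rest would all equal their midpoint. So the diameter is at least $n-3$. ∎

### Outline

Following Elekes and Sharir [ES], we compare $A\subset\mathbb C$ with its rotated copies. As $u$ runs over the unit circle, the $n^2$ points $q-up$, with $p,q\in A$, move in a disc of radius $2\operatorname{diam}A$. If $K=n/\operatorname{diam}A$ is large, they are crowded.

By separation, each crowd is an exact congruence between two subsets of $A$. Orientation-preserving congruences last only briefly, so most crowds come from orientation-reversing ones (§2). A single length scale accounts for at most an $O(1/K)$ share of this crowding (§3).

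The main work is to sum over scales without loss. We show that crowding at several scales forces congruences between large subsets (§4–5), and that such congruences can contribute at only a few scales (§6).

### Results used

We write $X\lesssim Y$ or $X=O(Y)$ for a bound with an absolute constant. Besides the Balog–Szemerédi–Gowers and Plünnecke–Ruzsa theorems [TV], we use three results.

**(GK)** [GK, Theorems 2.10, 2.11]. Given at most $N$ lines in $\mathbb R^3$, with at most $\sqrt N$ in any plane, and $3\le m\le\sqrt N$, there are $O(N^{3/2}m^{-2})$ points lying on at least $m$ lines. This also holds for $m=2$ if at most $\sqrt N$ lines lie in any regulus.

**(Aff)** [PRRW, Theorem 2.1]. Let $G$ be a finite set of invertible maps $\xi\mapsto a\xi+b$ of $\mathbb C$, with at most $M$ of the points $(a,b)$ on any complex line. Then $g_1^{-1}g_2=g_3^{-1}g_4$ has $O(M^{1/2}|G|^{5/2})$ solutions in $G$.

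**(BR)** [Sa, Theorem 1.1]. Let $Y\subset\mathbb C$ be finite, with $|Y+Y|\le F|Y|$ and $F\ge2$. Then $2Y-2Y$ contains a symmetric generalized arithmetic progression of rank $O(\log^6F)$ and size at least $\exp(-O(\log^7F))|Y|$.

## 2. Edges, mirrors and events

Suppose Theorem 1 fails. Take a counterexample, and pass to a subset $A$ with at least two points that maximizes $K=|A|/\operatorname{diam}A$. Put $n=|A|$. We may assume that $K$ exceeds any prescribed constant. By maximality, every disc satisfies
$$|A\cap D(x,r)|\le 2Kr\qquad(r\ge1).\tag{1}$$

Let $Z=A\times A\subset\mathbb C^2$, with the norm $|(p,q)|=\max(|p|,|q|)$ and balls $B(z,r)$. Elements of the unit circle $\mathbb T$ are called *times*. For $I\subset\mathbb T$, $|I|$ is its normalized measure. A *scale* is a power of two $R\geq1$.

The *position* of $z=(p,q)$ at time $u$ is $s_z(u)=q-up$. Put $d_u(z,z')=|s_z(u)-s_{z'}(u)|$. This is $|z-z'|$-Lipschitz in $u$.

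Distinct points $z=(p,q)$ and $z'=(p',q')$ of $Z$ form an *edge* if $|p-p'|=|q-q'|$. The edge has *scale* $R$ if $R\le|z-z'|<2R$. Its *collision time* and *slope* are
$$\tau(zz')=\frac{q'-q}{p'-p},\qquad v(zz')=\frac{q'-q}{\overline{p'-p}}.$$
For an edge, $d_u(z,z')=|z-z'|\,|u-\tau(zz')|$. By separation, *any two distinct points with $d_u(z,z')<1$ form an edge.*

A *mirror* is a set $\sigma=\{(p,v\bar p+b):p\in\mathbb C\}$ with $|v|=1$. Any two points of $Z\cap\sigma$ form an edge of slope $v$, and each edge lies in a unique mirror. At each time the positions of the points of a mirror are collinear, because $p\mapsto v\bar p-up$ has real rank one.

**Lemma 3.** *Let $xy$ and $xy'$ be distinct edges. Suppose that $yy'$ is an edge, or that for some $u$*
$$\big(|x-y'|\,d_u(x,y)+|x-y|\,d_u(x,y')\big)\,|v(xy)-v(xy')|<|y-y'|.$$
*Then $\tau(xy)=\tau(xy')$ or $v(xy)=v(xy')$.*

*Proof.* Let $a$ and $b$ be the distances between the first coordinates, and between the second coordinates, of $y$ and $y'$. The law of cosines and the formula for a difference of cosines give
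$$|a^2-b^2|=|x-y|\,|x-y'|\,|\tau(xy)-\tau(xy')|\,|v(xy)-v(xy')|.$$
If $a\ne b$, separation gives $|a^2-b^2|\ge a+b\ge|y-y'|$. So either hypothesis forces $a=b$. ∎

If a family of pairs has the property that any two agree in some coordinate, then all agree in the same coordinate. Hence:

**(M)** If some edges $xy$ at $x$ satisfy $d_u(x,y)\le1/4$ and do not all have the same collision time, then they all lie in one mirror.

Call an edge $xy$ *$\delta$-thin at $x$* if there are a time $u$ and an edge $xy'$ with $\tau(xy')\neq\tau(xy)$ and $d_u(x,y),d_u(x,y')\le\delta$. We call $(u,y')$ a *witness*.

### The measure on events

Fix a small absolute constant $\varepsilon>0$, and tile the plane by squares of diameter $\varepsilon^2$. A *cell* at time $u$ is the set of points of $Z$ whose positions lie in one square. There are $O(n^2/K^2)$ nonempty cells. Put $k=c_0K^2$, with $c_0>0$ so small that cells with fewer than $k$ points contain at most $n^2/4$ points in total.

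Call $u$ *bad for $z$* if some edge $zy$ has $d_u(z,y)\le\varepsilon^2$, and all edges $zy$ with $d_u(z,y)\le\varepsilon$ have the same collision time. We claim that the bad times have measure at most $1/4$.

Let $r(t)$ be the least length of an edge at $z$ with collision time $t$. A bad $u$ satisfies $|u-t|\le\varepsilon^2/r(t)$ for one collision time $t$, and $|u-t'|>\varepsilon/r(t')$ for all the others. If $t\ne t'$ both arise in this way and $r(t')\le r(t)$, then $|t-t'|>(\varepsilon-\varepsilon^2)/r(t')$. So the arcs $|u-t|\le\varepsilon/(3r(t))$ are disjoint. The bad times therefore have measure at most an absolute multiple of $\varepsilon$, which proves the claim.

A cell is *good* at time $u$ if it has at least $k$ points and contains a point $z$ for which $u$ is not bad. On average over $u$, at least $n^2/2$ points lie in good cells.

For such $z$, the set $\{y:d_u(z,y)\le\varepsilon\}$ is not contained in the graph of an orientation-preserving isometry. So at each of its points, two of its edges have different collision times. Thus *a good cell lies in a mirror, and all its edges are $2\varepsilon$-thin at both ends.*

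An *event* is a triple $(u,z,z')$, where $z\ne z'$ lie in a good cell $\Gamma$ at time $u$, and $\Gamma$ has a *third point* $y\notin\{z,z'\}$ with
$$|y-z|,\ |y-z'|\le|z-z'|.$$
The scale, slope and mirror of the event are those of the edge $zz'$. Give the event weight $du/|\Gamma|$, and call the resulting measure $\nu$ *mass*. It is symmetric in $z,z'$.

Every triple has a longest side, so at least a third of the pairs in a good cell give events. Hence
$$n^2/8\le\nu(\text{all events})\le n^2.\tag{2}$$
We use the following facts repeatedly.

* Events with a given endpoint and time in $E\subset\mathbb T$ have mass $O(|E|)$.
* An event of scale $R$ has $|u-\tau(zz')|\le1/R$.
* An edge of scale $R$ carries mass $O(1/(kR))$.

An event is *in* a set if both its endpoints are.

## 3. Two estimates at a single scale

**Lemma 4.** *For $Z'\subset Z$, the events of scale $R$ in $Z'$ have mass $O(|Z'|/K)$. Those whose cell has at least $t$ points have mass $O(K|Z'|/t)$.*

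*Proof.* It suffices to show that $Z'$ has $O(KR|Z'|)$ edges of scale $R$ that are $2\varepsilon$-thin at both ends.

Say that a mirror *owns* $(x,u)$ if it contains an edge $xy$, $\frac14$-thin at $x$, with $d_u(x,y)\le\frac14$. At most one mirror owns $(x,u)$. Indeed, two such edges in different mirrors have the same collision time by Lemma 3. A witness for the longer edge is then a witness for both, and (M) puts them in one mirror.

Fix a mirror $\sigma$ and a dyadic square of side $R$ in the plane. Let $\mathcal G$ consist of the edges being counted that lie in $\sigma$ and have an endpoint whose first coordinate is in this square. We will show that $\sigma$ owns pairs $(x,u)$ of total measure $\gtrsim|\mathcal G|/(KR)$, with $x$ an endpoint of $\mathcal G$. Each $x$ occurs for $O(1)$ squares, so summing over mirrors and squares then proves the lemma.

Translate $A$ so that the square is centred at $0$. The endpoints of $\mathcal G$ have $|p|\le3R$, and by (1) there are at most $6KR$ of them. For $e=xx'\in\mathcal G$ put
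$$c(e)=\big(R\tau(e),\,s_x(\tau(e))\big)\in\mathbb C^2.$$
Let $V(e,W)$ be the set of endpoints of edges $e'\in\mathcal G$ with $|c(e')-c(e)|\le W$. Let $W(e)$ be the largest $W\in2^{\mathbb Z}$ with $|V(e,W)|\ge100W/\varepsilon$. Then $W(e)\le KR$.

Choose edges $e_i$ greedily, in decreasing order of $W_i=W(e_i)$, so that the balls $B(c(e_i),10W_i)$ are disjoint. Every $c(e)$ lies in some $B(c(e_i),32W_i)$. By maximality of $W_i$,
$$|\mathcal G|\le\sum_i|V(e_i,32W_i)|^2\lesssim\sum_iW_i^2.$$

Put $V_i=V(e_i,W_i)$ and $J_i=\{u:|u-\tau(e_i)|\le W_i/R\}$. For $(x,u)\in V_i\times J_i$, the point $(Ru,s_x(u))$ is within $7W_i$ of $c(e_i)$. So the sets $V_i\times J_i$ are disjoint. Each has measure
$$|V_i||J_i|\gtrsim W_i\min(1,W_i/R)\ge W_i^2/(KR).$$
It remains to show that $\sigma$ owns a third of each. Drop the index $i$.

At each time in $J$, the positions of $V$ lie in a segment of length $14W$. At most $28W/\varepsilon$ points of $V$ have no other point of $V$ within $d_u$-distance $\varepsilon$; there are none if $14W\le\varepsilon$. So for at least two thirds of $V\times J$ there is $y\in V\setminus\{x\}$ with $d_u(x,y)\le\varepsilon$.

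Fix $x\in V$, and let $xx'$ be an edge that puts $x$ in $V$. Any such neighbour $y$ with $|x-y|\le R/(20W)$ gives an edge that is $\frac14$-thin at $x$:

* If $\tau(xy)\ne\tau(xx')$, then $(\tau(xx'),x')$ is a witness, since at that time $d(x,y)\le\varepsilon+1/10$.
* Otherwise the witness for $xx'$ works, since $|x-y|\le6|x-x'|$.

The remaining edges $xy$, which are not $\frac14$-thin, therefore have length $\gtrsim1/|J|$. Their arcs $\{u:d_u(x,y)\le\frac14\}$ meet $J$, have measure $O(|J|)$, and are disjoint when the collision times differ. The corresponding arcs $\{d_u\le\varepsilon\}$ thus cover at most an absolute multiple of $\varepsilon|J|$, which is at most $|J|/3$. ∎

We next use the Elekes–Sharir lines. With $u=(1+it)/(1-it)$, associate to $z=(p,q)$ the line
$$\ell_z=\{((1-it)s_z(u),t):t\in\mathbb R\}=\{(q-p-it(q+p),t):t\in\mathbb R\}\subset\mathbb C\times\mathbb R.$$
Rotating all second coordinates by a generic angle, we may assume that no collision time equals $-1$. Two lines then meet exactly when their points form an edge.

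For $|\lambda|=1$, the line $\ell_z$ lies in the plane $\operatorname{Re}(\bar\lambda\xi)=a+bt$ exactly when $q=\lambda^2\bar p+\lambda(a+ib)$. So planes correspond to mirrors, while points correspond to orientation-preserving isometries.

A mirror contains at most $\min(|A_1|,|A_2|)$ points of a finite product $A_1\times A_2$. Applying (GK) to $A_1\times A_2$ and to $\overline{A_1}\times A_2$ gives, for $m\ge3$,
$$\#\{\text{isometries }g:|g(A_1)\cap A_2|\ge m\}\lesssim(|A_1||A_2|)^{3/2}m^{-2}.\tag{3}$$

**Lemma 5.** *Let $Z'\subset Z$ have $N$ points. The events of scale $R$ in $Z'$ whose mirror contains at most $\sqrt N$ points of $Z'$ have mass $O(N^{3/2}/R+N/\sqrt R)$.*

*Proof.* Events with a given endpoint and a given collision time have mass $O(1/R)$.

While a plane or regulus contains more than $\sqrt N$ of the remaining lines, remove those lines as a group. There are at most $\sqrt N$ groups. A line meets the surface of each earlier group at most twice. So events joining a group to a later group, or to the leftover lines, have mass $O(N^{3/2}/R)$.

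By (GK), summed over dyadic $m$, the leftover lines have $O(N^{3/2})$ incidences with their intersection points. (Only $O(\sqrt N)$ points lie on $\sqrt N$ or more of them.) So events among these lines also have mass $O(N^{3/2}/R)$. Events inside a planar group are excluded by hypothesis.

Fix $x$ in a regulus group. Along a line of a regulus, the tangent plane is a projective function of the point. So for the edges $xx'$ in the group, $\tau(xx')$ determines $x'$, and $v(xx')=h(\tau(xx'))$ for a homeomorphism $h$ of $\mathbb T$. We may therefore split the partners $x'$ at scale $R$ into $O(\sqrt R)$ classes of diameter at most $R/4$, on each of which $\tau$ and $v$ vary by at most $1/(100\sqrt R)$.

By symmetry, it suffices to count events $(u,x,x')$ whose third point has $|y-x'|\ge R/2$. For $x''$ in the class of $x'$, we have $|y-x''|\ge R/4$ and
$$d_{\tau(xx'')}(x,y)\le3+\sqrt R/50.$$
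Lemma 3 gives $\tau(xx'')=\tau(xy)$ or $v(xx'')=v(xy)$. So the class has at most two members. These events at $x$ thus have mass $O(R^{-1/2})$. ∎

## 4. Dense clumps force rich mirrors

Let $x\in Z$ and $Y\subset Z\setminus\{x\}$ lie in one mirror. Say that $Y$ *$T$-surrounds* $x$ at time $u$ if there are $y_1,y_2\in Y$ with
$$d_u(x,y_i)\le T\quad\text{and}\quad|x-y_i|\le|y_1-y_2|\qquad(i=1,2).$$
In that case every point $y'$ has $|y'-y_i|\ge|x-y_i|/2$ for some $i$, and hence
$$|x-y_i|+|x-y'|\le5|y'-y_i|.\tag{4}$$

For an arc $I$ with $|I|\le1/3$, let $3I$ be the concentric arc of three times the length. Say that $Y$ *$T$-guards* $x$ on $I$ if one of the following holds:

* **(a)** Some $y\in Y$ has $d_u(x,y)\le T$ for all $u\in I$.
* **(b)** $Y$ $T$-surrounds $x$ at all times in $3I$ outside a set of measure at most $|I|/100$.

Among any three points whose positions lie in a segment of length $T$, one is surrounded by the other two. Markov's inequality therefore gives:

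**(G)** Suppose that $V\subset Z$ lies in a mirror, and that at each time in $3I$ its positions lie in a segment of length $\ell$. Then all but $O(1+\ell/T)$ points $x\in V$ are $T$-guarded on $I$ by $V\setminus\{x\}$.

The next lemma says that mirrors with close slopes essentially cannot guard a point at the same time.

**Lemma 6.** *Let $T\ge1$, $0<\delta\le1$ and $0<\rho\le4R$, and let $J$ be an arc. Fix $x\in Z$, a set $\mathcal F$ of events $(u,x,x')$ of scale $R$, and a set $Y$ of points joined to $x$ by edges of length at most $\rho$. Assume:*

1. *Every $x'$ is at distance at least $\delta R$ from $Y$.*
2. *The slopes of all the edges $xx'$ and $xy$, $y\in Y$, are within $\delta/(1000T)$ of each other.*
3. *For each $e\in\mathcal F$, with mirror $\sigma$, its time lies in a dyadic arc $I_e\subset J$ on which $Y\cap\sigma$ $T$-guards $x$. Moreover, the events of $\mathcal F$ with mirror $\sigma$ and time in $I_e$ have mass at most $\eta|I_e|$.*

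*Then $\nu(\mathcal F)\lesssim(\eta+\rho/(TR))|J|+1/R$.*

*Proof.* Call an event $(u,x,x')$ *blocked* if some $y\in Y$ outside its mirror has $d_u(x,y)\le100T$. Lemma 3 then gives $\tau(xx')=\tau(xy)$.

Suppose three blocked events, with mirrors $\sigma_i$ and blockers $y_i$, have distinct collision times $\tau_i$ within $T/\rho$ of each other. Then $d_{\tau_i}(x,y_j)\le T$, so Lemma 3 gives $y_j\in\sigma_i$ for $j\ne i$. Thus $\sigma_1$ and $\sigma_2$ both contain the edge $xy_3$, and $y_1\in\sigma_2=\sigma_1$. This is a contradiction.

So blocked events have $O(1+\rho|J|/T)$ collision times, and their mass is $O(1/R+\rho|J|/(TR))$.

For each $\sigma$, take the maximal arcs among the $I_e$ with $e$ unblocked and of mirror $\sigma$. This gives a family of pairs $(\sigma,I)$, where each $I$ contains the time of an unblocked event of $\sigma$. The unblocked mass is at most $\eta\sum|I|$, so it suffices to prove $\sum|I|\le3|J|$.

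The arcs guarded as in (a) are disjoint. Otherwise two of them, belonging to different mirrors, would be nested, and the event in the smaller would be blocked.

For a pair guarded as in (b), let $E$ be the set of times at which $Y\cap\sigma$ surrounds $x$. Let $I^\circ$ consist of those $u\in I\cap E$ such that $|U\cap E|\ge\frac9{10}|U|$ for every arc $U\ni u$ with $|U|\le|I|$. The Hardy–Littlewood weak-type inequality gives $|I^\circ|\ge|I|/2$. We finish by showing that the sets $I^\circ$ are disjoint.

Suppose $u$ lies in the sets belonging to $(\sigma,I)$ and $(\sigma',I')$, with $\sigma\ne\sigma'$. Among the points of $Y\cap(\sigma\cup\sigma')$ with $d_u(x,\cdot)\le T$, let $y'$ minimize $|x-y'|$. Say $y'\in\sigma'$. Put
$$U=\{u':d_{u'}(x,y')\le10T\}.$$
If $|U|\ge|I|$, then $d_{u'}(x,y')\le100T$ throughout $I$, which blocks the event of $(\sigma,I)$. So $|U|<|I|$.

The inequality $d_{u'}(x,y')\le T$ holds on at most a tenth of $U$. Hence there is a time $u_1$ with $T<d_{u_1}(x,y')\le10T$ at which $Y\cap\sigma$ surrounds $x$. Choose $y_i$ as in (4). Lemma 3 gives $\tau(xy_i)=\tau(xy')$.

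Since $d_{u_1}(x,y_i)<d_{u_1}(x,y')$, it follows that $|x-y_i|<|x-y'|$, and so $d_u(x,y_i)\le T$. This contradicts the choice of $y'$. ∎

A *box* of scale $R$ is a product $Q=Q_1\times Q_2$ of dyadic squares of side $R$. Let $Q^*=Q_1^*\times Q_2^*$ be the product of the concentric squares of side $5R$.

Let $w\lesssim1/K$ be a power of two. Thus $w$ is small and $K\lesssim1/w$. Put $L=w^{-160}$. Call $z\in Z$ *old* for $(R,w)$ if
$$|Z\cap B(z,10r)|\ge w^3r^2\quad\text{for some scale }r\in[L,R/L],$$
and *young* otherwise.

**Proposition 7.** *Let $Q$ be a box of scale $R\ge L^2$. Apart from mass $O(w^{10}R^2)$, every event of scale $R$ in $Q^*$ with an old endpoint has a mirror containing at least $w^{60}R$ points of $Z\cap Q^*$.*

*Proof.* Put $N=|Z\cap Q^*|\lesssim w^{-2}R^2$. By symmetry, consider only events $(u,z,z')$ with $z'$ old. Call mass $O(w^{10}R^2)$ *negligible*.

By the Vitali selection, the old points of $Z\cap Q^*$ can be partitioned into *clumps* $P\subset B(z_P,20r_P)$, with scales $r_P\in[L,R/L]$, so that the balls $B(z_P,10r_P)$ are disjoint and each contains at least $w^3r_P^2$ points of $Z$. By (1),
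$$\sum_Pr_P^2\lesssim w^{-5}R^2.\tag{5}$$

**Step 1: bounded overlap.** Discard the events whose cell has more than $w^{-13}$ points. They are negligible by Lemma 4.

Let $C_1$ be a large absolute constant. Discard also the events for which $d_u(z,z_P)\le C_1r_P$ for more than $w^{-28}$ clumps $P$. Comparing areas and using (5), at each time these occupy $O(w^{23}R^2)$ cells. Each such cell has weight at most $w^{-13}$, so they too are negligible. Let $\mathcal E$ be the set of remaining events.

The events of $\mathcal E$ with a given $z$ and with $z'$ in a given $P$ form an *outer class*. Their slopes differ by $O(r_P/R)=O(1/L)$. They all have $d_u(z,z_P)\le41r_P$, and the first coordinates of $z$ and $z_P$ are at least $R/2$ apart. So their times differ by $O(r_P/R)$.

For each nonempty outer class, choose an arc $J(z,P)$ centred at the time of one of its events, with length a fixed constant times $r_P/R$. Take the constant so large that $J(z,P)$ contains every dyadic arc of length at most $r_P/R$ containing the time of an event of the class.

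Suppose several arcs $J(z,P)$ share a point, and let $u_0$ be the centre of the shortest. Then $d_{u_0}(z,z_P)\le C_1r_P$ for all of them, provided $C_1$ was chosen large enough. There are thus at most $w^{-28}$ of them, and
$$\sum_P|J(z,P)|\le w^{-28}.\tag{6}$$

**Step 2: stopping arcs.** Partition the circle of slopes into $w^{-53}$ equal arcs. The events of $\mathcal E$ with a given $z'$ and with slope in a given arc form an *inner class*. Set
$$\eta_1=w^{40},\quad T_1=w^{-52},\quad\eta_2=w^{65},\quad W=w^{-77},\quad T_2=w^{-78}.$$

Let $e=(u,z,z')\in\mathcal E$ have mirror $\sigma$, with $z'\in P$. Consider dyadic arcs $I\ni u$ with $|I|\le r_P/R$. Let $m_1(I)$ be the mass of the events in the outer class of $e$ with mirror $\sigma$ and time in $I$. Define $m_2(I)$ in the same way using the inner class. Let $I_j$ be the largest such arc with $m_j(I)\ge\eta_j|I|$, and put $|I_j|=0$ if there is none.

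Suppose first that $|I_1|=r_P/R$. Then $|\sigma\cap P|\gtrsim\eta_1r_P$. By (1) and (3), the sum of $|\sigma\cap P|$ over such mirrors is $O(K^3r_P^2/\eta_1)$.

If $\sigma$ has fewer than $w^{60}R$ points in $Z\cap Q^*$, each pair $(z',\sigma)$ carries mass $O(w^{60})$. By (5), these events have total mass $O(w^{60-3-40-5}R^2)$, which is negligible.

It remains to show that the events with $|I_1|<r_P/R$ are negligible.

**Step 3: finding guards.** To all but a negligible set of these events we assign a dyadic arc $I_e\ni u$, with $|I_e|\le r_P/R$, of one of two kinds.

* *Inner kind:* $m_2(I_e)\le\eta_2|I_e|$, and $z'$ is $T_1$-guarded on $I_e$ by points of $\sigma$ within distance $R/W$ of $z'$.
* *Outer kind:* $m_1(I_e)\le\eta_1|I_e|$, and $z$ is $T_2$-guarded on $I_e$ by points of $\sigma$ within distance $4R$ of $z$ and at distance at least $R/(2W)$ from $P$.

*Case 0: $|I_1|,|I_2|<W/R$.* Take $|I_e|=W/R$, and let $y$ be the third point of $e$. If $|y-z'|\le R/W$, then $d(z',y)=O(1)$ throughout $I_e$, and $e$ is of the inner kind. Otherwise $y$ is at distance at least $R/(2W)$ from $P$, and $d(z,y)=O(W)$ throughout $I_e$. Then $e$ is of the outer kind.

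*Case 1: $|I_1|\ge\max(W/R,|I_2|)$.* Let $I_e$ be the dyadic parent of $I_1$. Then $m_2(I_e)<\eta_2|I_e|$. Let $V\subset\sigma\cap P$ be the set of second endpoints of the events counted by $m_1(I_1)$.

Throughout $3I_e$, the positions of $V$ are within $O(R|I_1|)$ of the position of $z$. By (G), all but $O(R|I_1|/T_1)$ points of $V$ are $T_1$-guarded by the others. If $z'$ is guarded, $e$ is of the inner kind.

The edges from $z$ to unguarded points carry mass
$$O(|I_1|/T_1)=O\big(m_1(I_1)/(\eta_1T_1)\big).$$
For fixed $z,P,\sigma$, the maximal arcs $I_1$ are disjoint. So the total loss is $O(N/(\eta_1T_1))$, which is negligible.

*Case 2: $|I_2|\ge W/R$ and $|I_2|>|I_1|$.* Take $I_e=I_2$. Then $m_1(I_e)<\eta_1|I_e|$. Let $V\subset\sigma$ be the set of first endpoints of the events counted by $m_2(I_2)$. They are at distance between $R$ and $2R$ from $z'$.

By (G), all but $O(R|I_2|/W)$ of them are $T_2$-guarded by the others. If $z$ is guarded, $e$ is of the outer kind. As in Case 1, the total loss is $O(N/(\eta_2W))$, which is negligible.

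**Step 4: applying Lemma 6.** In each inner class, apply Lemma 6 to the events of the inner kind, with the endpoints interchanged. Take $x=z'$, $T=T_1$, $\delta=1/2$, $\rho=R/W$ and $J=\mathbb T$, and let $Y$ be the union of the guarding sets. The slopes differ by $O(w^{53})$, so the hypotheses hold. Each class contributes $O(\eta_2)$. The total is $O(w^{-53}\eta_2N)$, which is negligible.

In each outer class, apply Lemma 6 to the events of the outer kind. Take $x=z$, $T=T_2$, $\delta=1/(2W)$, $\rho=4R$ and $J=J(z,P)$, and again let $Y$ be the union of the guarding sets. The slopes differ by $O(w^{160})$, while $\delta/T=w^{155}/2$. Each class contributes $O(\eta_1|J(z,P)|)$. By (6), the total is $O(w^{-28}\eta_1N)$, which is negligible. ∎

## 5. Reduction to rich mirrors

For a box $Q$ of scale $R$, let $\nu(Q)$ be the mass of the events of scale $R$ with first endpoint in $Q$. We call these the events of $Q$; they lie in $Q^*$. Put $N(Q)=|Z\cap Q^*|$. At each scale, $\sum_QN(Q)=625n^2$.

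If $\nu(Q)>0$, the *level* of $Q$ is the power of two $w$ with
$$wN(Q)<\nu(Q)\le2wN(Q).$$
By Lemma 4, $w\lesssim1/K$. A mirror contains at most $\sqrt{N(Q)}$ points of the product set $Z\cap Q^*$. So, with $L=w^{-160}$, Lemma 5 gives
$$N(Q)\gtrsim w^2R^2\qquad\text{if }R\ge L^2.\tag{7}$$

Call $Q$ *early* if $R<L^2$, or if at least $w^{5/6}N(Q)$ points of $Z\cap Q^*$ are young for $(R,w)$. Otherwise call $Q$ *late*.

**Lemma 8.** *The early boxes have total mass $O(K^{-1/7}n^2)$. A late box of scale $R$ and level $w$ has $\nu(Q)\gtrsim w^3R^2$, and at least half of this mass is on mirrors with at least $w^{60}R$ points in $Z\cap Q^*$.*

*Proof.* Fix $w$ and $z$. Suppose $z\in Q_0^*$, where $Q_0$ has level $w$ and scale $R_0\ge L^2$. By (7), $z$ is old at every scale $R\ge LR_0$. Hence there are only $O(\log(1/w))$ boxes $Q$ of level $w$ with $z\in Q^*$ for which $R<L^2$ or $z$ is young.

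The early boxes of level $w$ therefore have mass $O(w^{1/6}\log(1/w)\,n^2)$. Summing over $w\lesssim1/K$ proves the first assertion.

Let $Q$ be late, and put $N=N(Q)$. By (7), $\nu(Q)\gtrsim w^3R^2$. So Proposition 7 handles the events with an old endpoint.

Let there be $\lambda N$ young points, where $\lambda<w^{5/6}$. If $\lambda\le w^2$, the events between young points have mass at most $w^2N$.

Otherwise, a mirror with more than $\sqrt{\lambda N}$ young points has $\gtrsim w^2R$ points in $Z\cap Q^*$. By Lemmas 4 and 5, and since $\sqrt N\lesssim KR$, the other events between young points have mass
$$\lesssim N\min\big(\lambda/K,\ \lambda^{3/2}K+R^{-1/2}\big)\le N(\lambda^{5/4}+R^{-1/2})\lesssim w^{25/24}N.$$
In both cases this is a small fraction of $\nu(Q)$. ∎

## 6. Rich mirrors contribute at few scales

Let $\mu(R)n^2$ be the total mass of the late boxes of scale $R$. By Lemma 4, $\mu(R)\lesssim1/K$.

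**Proposition 9.** *For every power of two $\gamma\lesssim1/K$, the set $S=\{R:\gamma<\mu(R)\le2\gamma\}$ has at most $\gamma^{-3/4}$ elements.*

This completes the proof of Theorem 1. Indeed, it gives $\sum_R\mu(R)\lesssim K^{-1/4}$. With Lemma 8, the total mass is $O(K^{-1/7}n^2)$, which contradicts (2) for large $K$.

To prove the proposition, note that $|S|\le1/\gamma$ by (2), and that $K\lesssim1/\gamma$. Put
$$F=\gamma^{-131},\qquad H=\exp(\log^8(1/\gamma)),\qquad\beta=H^{-10},\qquad\Lambda=\log^{15}(1/\gamma).$$
Remove from $S$ the $O(\log H)$ scales below $1/\beta$. It suffices to show that at most $\gamma^{-2/3}\log^{O(1)}(1/\gamma)$ scales remain.

### Structured pieces

Call a set $Y\subset A$ *flat* at scale $r$ if its intersection with each disc of radius $10r$ lies in a strip of width $\beta r$. Call it *sparse* at scale $r$ if each such intersection has at most $\beta r$ points.

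A *piece* is a set $Y\subset A$ together with a partition of all scales into:

* at most $\Lambda$ intervals of scales at which $Y$ is flat;
* at most $\Lambda$ *exceptional* scales;
* a set of scales at which $Y$ is sparse.

A subset of a circle of radius $a$ is a piece. It is flat for $r\le\beta a/1000$ and for $r\ge2a/\beta$.

**Lemma 10.** *Let $R\ge1/\beta$, and let $A_1,A_2\subset A$ have at most $FR$ points each. Suppose that at least $R/F$ mirrors each contain at least $R/F$ points of $A_1\times A_2$. Then $A_1$ contains a piece with at least $R/H$ points.*

*Proof.* The first step is a version of Elekes's theorem on rich lines in grids; compare [PRRW].

Regard the mirrors as a set $G$ of maps $\xi\mapsto v\xi+b$ acting on $A_0=\overline{A_1}$. By Cauchy–Schwarz,
$$\sum_{g,h\in G}|gA_0\cap hA_0\cap A_2|\ge|G|^2R/F^3.$$
So at least $|G|^2/(2F^4)$ pairs have $|A_0\cap g^{-1}hA_0|\ge R/(2F^3)$. By (3), $g^{-1}h$ takes $O(F^9R)=O(F^{10}|G|)$ values on these pairs.

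Thus $g_1^{-1}g_2=g_3^{-1}g_4$ has $\gtrsim|G|^3/F^{18}$ solutions. By (Aff), at least $R/F^{O(1)}$ of the points $(v,b)$ lie on one line.

If the line has the form $b=\xi_1-v\xi_0$, these maps all send $\xi_0$ to $\xi_1$. The pairs $(\xi,g\xi)\in A_0\times A_2$ with $\xi\ne\xi_0$ are then distinct, and there are at least $R^2/F^{O(1)}$ of them. Some point of $A_2$ occurs in at least $R/F^{O(1)}$ pairs. The corresponding points $\xi$ lie on a circle about $\xi_0$, and we are done.

Otherwise these maps share $v$, and
$$\sum_b|(vA_0+b)\cap A_2|^2\ge R^3/F^{O(1)}.$$
The left side is at most the geometric mean of the additive energies of $A_1$ and $A_2$. Hence $A_1$ has additive energy at least $R^3/F^{O(1)}$. The Balog–Szemerédi–Gowers theorem gives $Y_1\subset A_1$ with $|Y_1|\ge R/F^{O(1)}$ and $|Y_1+Y_1|\le F^{O(1)}|Y_1|$.

Let $X\subset2Y_1-2Y_1$ be the progression given by (BR), of rank $d\lesssim\log^6(1/\gamma)$. By Plünnecke–Ruzsa, $|Y_1-X|\le F^{O(1)}|Y_1|$. Averaging gives a set $Y=Y_1\cap(x+X)$ with
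$$|Y|\ge|X|/F^{O(1)}\ge R/H.$$
We show that $Y$ is a piece.

Write $X=\pi(\mathbb Z^d\cap\Omega)$, where $\pi:\mathbb R^d\to\mathbb C$ is linear and $\Omega=\prod[-N_i,N_i]$ with positive integers $N_i$. For integers $t\geq1$, put $X_t=\pi(\mathbb Z^d\cap t\Omega)$. Then $|X_t|\le t^d|X|$.

For $\rho\ge1$, (1) shows that $Y$ has at least $|Y|/(4K\rho)$ points at mutual distances exceeding $2\rho$. Their sums with $X_t\cap D(0,\rho)$ are distinct elements of $x+X_{t+1}$. Hence
$$|X_t\cap D(0,\rho)|\le F^{O(1)}(t+1)^d\rho.\tag{8}$$

For a scale $r$, let $V_r$ be the real span of
$$\{m\in\mathbb Z^d\cap2\Omega:|\pi m|\le20r\}.$$
These spaces increase with $r$, so the scales split into at most $d+1$ intervals on which $V_r$ is constant. On one such interval, let $a\ge0$ be the inradius of the symmetric convex set $\pi(2\Omega\cap V_r)$.

This convex set lies in a strip of width $2a$. It contains every difference of points of $Y$ of length at most $20r$. So $Y$ is flat when $r\ge2a/\beta$.

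Now suppose $r\le a$. Choose a basis of $V_r$ from its defining set. Rounding coordinates in this basis shows that every point of $D(0,a)$ is within $10dr$ of $X_{d+2}$. So $X_{d+2}$ contains $\gtrsim(a/(dr))^2$ points of modulus $O(da)$ at mutual distances exceeding $40r$.

Let $Y'$ be the intersection of $Y$ with a disc of radius $10r$, and let $y_0\in Y'$. Adding $Y'-y_0\subset X_2$ to the separated points gives distinct elements of $X_{d+4}\cap D(0,O(da))$. By (8),
$$|Y'|\le Hr^2/a.$$
So $Y$ is sparse when $r\le\beta a/H$. Each interval therefore has $O(\log H)$ exceptional scales, and there are fewer than $\Lambda$ in all. ∎

### Proof of Proposition 9

**Step 1: active boxes.** Fix $R\in S$. Call a late box of scale $R$ *active* if its level is at least $\gamma/2500$. The other late boxes have total mass at most $\gamma n^2/2$.

Call a mirror *rich* for $Q$ if it contains at least $\gamma^{61}R$ points of $Z\cap Q^*$. From now on, consider only events of active boxes with rich mirrors. By Lemma 8, they have mass at least $\gamma n^2/4$.

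Each active box has $\nu(Q)\gtrsim\gamma^3R^2$, so by (2) there are $O(n^2/(\gamma^3R^2))$ of them. We may therefore discard mass $O(\gamma^5R^2)$ from each, and we now call such mass *negligible*.

By (1) and (3), a box has $O(\gamma^{-125}R)$ rich mirrors, each with $O(R/\gamma)$ points in $Z\cap Q^*$. Each edge has mass $O(1/R)$. Hence:

**(N)** The events on any $R/F$ mirrors are negligible. If at most $R/F$ points are marked in each mirror, the events with an endpoint marked in their mirror are negligible.

**Step 2: covering by pieces.** Go through $R\in S$ in decreasing order. While some disc of radius $10R$ contains a piece consisting of at least $R/H$ unused points, select that piece and declare its points used. Say that it is *born* at $R$.

The selected pieces are disjoint. By (1), a disc of radius $10R$ meets $O(|S|KH)$ pieces born at scales at least $R$, and hence at most $H^2$ of them.

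Fix $R\in S$ and an active box $Q$. Let $U$ be the set of points still unused after stage $R$. By Lemma 10, fewer than $R/F$ mirrors contain $R/F$ or more points of $(U\cap Q_1^*)\times(A\cap Q_2^*)$. The same holds with the coordinates interchanged.

Also, at most $H^2\beta R\le R/F$ points of each $Q_i^*$ belong to pieces that are born at scales at least $R$ and are sparse at $R$.

So, by (N), we may restrict to events $(u,(p,q),(p',q'))$ such that each of $p,p',q,q'$ lies in a piece that is born at a scale at least $R$ and is not sparse at $R$.

**Step 3: critical scales.** A *strand* is a pair $(Y,\mathcal I)$, where $Y$ is a selected piece and $\mathcal I$ is a nonempty intersection of one of its flat intervals with
$$\{R\in S:R\le\text{the birth scale of }Y\}.$$
The strand is *alive* at the scales in $\mathcal I$, and its *top* is $\max\mathcal I$.

Number $S$ in increasing order, and call the dyadic intervals in this numbering *blocks*. A point $x$ of a piece *watches* a block if the block or its sibling contains the top of a strand of that piece. Each point watches $O(\Lambda\log(1/\gamma))$ blocks.

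For a block $I$ and $R\in S$ with $R\le\min I$, let $N_I(x,\rho,R)$ count the strands that have top in $I$, are alive at $R$, and meet $D(x,\rho)$. This count is nondecreasing in both $\rho$ and $R$. It is at most $\Lambda H^2$ when $\rho\le3R$.

Call $R\in S$ *critical* for $x$ if it is exceptional for the piece of $x$, or if
$$N_I(x,\beta R,R)<\tfrac23N_I(x,3R,R)\tag{9}$$
for some watched block $I$ with $R\le\min I$.

If (9) holds at $R$ and $R'\le\beta R/3$, then
$$N_I(x,3R',R')<\tfrac23N_I(x,3R,R).$$
So for each block, (9) holds at $O(\log^2H)$ scales. Let $\theta_Rn$ be the number of points for which $R$ is critical. We have shown that
$$\sum_{R\in S}\theta_R\le\log^{O(1)}(1/\gamma).\tag{10}$$

**Step 4: events without critical points.** Suppose that $R$ is critical for neither $p$ nor $p'$. Then each lies in a strand alive at $R$.

If the two tops agree, let $I$ be the singleton block containing them. Otherwise, let $I$ be the upper child of the smallest block containing both tops. In either case both points watch $I$, the block contains one of the two tops, and $R\le\min I$.

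Put $a=N_I(p,\beta R,R)$ and $a'=N_I(p',\beta R,R)$, so that $a+a'>0$. Both small discs lie in $D(p,3R)\cap D(p',3R)$. If no strand were counted by both $a$ and $a'$, the failure of (9) at both points would give
$$a+a'\le\tfrac32\min(a,a'),$$
which is impossible.

So some piece, born at a scale at least $R$ and flat at $R$, comes within $\beta R$ of both $p$ and $p'$. The direction of the line $pp'$ is therefore within $O(\beta)$ of one of at most $H^2$ directions depending only on $p$ and $R$.

Fix the endpoint $(p,q)$ and the mirror, of slope $v$. Since $\tau=v\,\overline{(p'-p)}/(p'-p)$ and $1/R\le\beta$, the time of the event lies in a set of measure $O(H^2\beta)$. These events thus have mass $O(\gamma^{-126}R^2H^2\beta)$ in each box, which is negligible.

The same argument applies to $q,q'$. We may therefore assume that $R$ is critical for at least one of $p,p'$ and for at least one of $q,q'$.

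**Step 5: events with critical points.** In an active box, put $A_i=A\cap Q_i^*$. Let $A_i'\subset A_i$ consist of the points for which $R$ is critical.

Events with an endpoint in $A_1'\times A_2'$ have mass $O(|A_1'||A_2'|)$. Every other remaining event joins $A_1'\times A_2$ to $A_1\times A_2'$. Let $m_1(\sigma)$ and $m_2(\sigma)$ be the numbers of points of a mirror $\sigma$ in these two products.

By (N), we may assume that both numbers exceed $R/F$. They then lie in $O(\log(1/\gamma))$ dyadic ranges. So (3) and Cauchy–Schwarz bound the mass of these events by a constant times
$$\frac1{kR}\sum_\sigma m_1(\sigma)m_2(\sigma)\lesssim\frac{\log(1/\gamma)}{kR}\big(|A_1'||A_1||A_2'||A_2|\big)^{3/4}.$$
Since $(|A_1||A_2|)^{1/2}\lesssim KR\lesssim kR$, the remaining mass in the box is
$$\lesssim\log(1/\gamma)\prod_{i=1}^2|A_i'|^{3/4}|A_i|^{1/4}.$$

Sum over $Q_1$ and $Q_2$, using Hölder's inequality in each factor. The remaining mass at scale $R$ is $\gtrsim\gamma n^2$, so
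$$\gamma\lesssim\log(1/\gamma)\,\theta_R^{3/2}\qquad(R\in S).$$
With (10), this gives $|S|\le\gamma^{-2/3}\log^{O(1)}(1/\gamma)$. Proposition 9 and Theorem 1 follow. ∎
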